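\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Superrigidity of Baumslag--Solitar group actions on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

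\begin{abstract}
Let $a$ and $b$ be $C^\infty$ diffeomorphisms of a closed surface such that $ab^ma^{-1}=b^n$, where $m,n$ are nonzero and $|m|\neq|n|$. We prove that a power of $b$ is the time-one map of a $C^\infty$ flow, and that $a$ rescales time in this flow by the factor $n/m$. The corresponding statement is false in class $C^r$ for every finite $r$.

It follows that a Baumslag--Solitar group with a faithful smooth action on a closed surface is residually finite, and that every smooth action of $\SL_2(\Z[1/n])$ on a closed surface virtually comes from an action of the universal cover of $\SL_2(\R)$.
\end{abstract}

\maketitle

\section*{Introduction}

Most diffeomorphisms do not embed in a flow. We show that on a surface a single algebraic relation forces a power of a diffeomorphism to do so. Let $m,n$ be nonzero integers with $|m|\ne|n|$. The Baumslag--Solitar group
\[
\BS(m,n)=\langle a,b\mid ab^ma^{-1}=b^n\rangle
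\]
acts on the line by $a(x)=(n/m)x$ and $b(x)=x+1$. The closure of its image in the affine group is a Lie group $\R\rtimes\Z$. We prove that:
\begin{itemize}
\item every $C^\infty$ action of $\BS(m,n)$ on a closed surface comes from a $C^\infty$ action of $\R\rtimes\Z$, up to a factor of finite order in $b$;
\item for each finite $r$, there are $C^r$ actions of $\BS(1,n)$ on the torus that do not come in this way even from a continuous action of $\R\rtimes\Z$.
\end{itemize}
The first statement assumes no invariant area, no hyperbolicity, no condition on isotopy classes, and no closeness to a model.

Burslem and Wilkinson \cite{BW} classified the real-analytic actions of $\BS(1,n)$ on the circle. Their proof uses the vector field that Szekeres's theorem attaches to a contraction of an interval. A surface diffeomorphism carries no such vector field in general. We construct one from the relation itself, by a method that works in any dimension provided that the orbits of $b$ are short. We then use topology to show that on a surface the orbits of a power of $b$ are always short.

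\section{Statement of results}

\subsection{Notation and preliminary definitions}

Smooth means $C^\infty$, and $\Diff(M)$ is the group of smooth diffeomorphisms of $M$. A closed manifold need not be connected or orientable. We write $\exp(tX)$ for the flow of a vector field $X$. Throughout, $m$ and $n$ are nonzero integers with $|m|\neq|n|$.

We regard a closed manifold $M$ as a submanifold of some $\R^D$. The \emph{displacement} of $b\in\Diff(M)$ is the Lipschitz function
\[
\eta(x)=|b(x)-x|.
\]
A quantity is $O(\eta^R)$ if its norm at $x$ is at most $C\eta(x)^R$, with $C$ independent of $x\in M$. Constants called $C$ may change from line to line.

\begin{definition}
A diffeomorphism $b\in \Diff(M)$ is \emph{slow} if:
\begin{enumerate}
\item[(S1)] there are $C,\eps>0$ such that $\sum_{j=0}^{N-1}\eta(b^jx)\le CN^{1-\eps}$ for all $x\in M$ and $N\geq1$;
\item[(S2)] $Db(p)$ is unipotent at every fixed point $p$ of $b$.
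\end{enumerate}
\end{definition}

This does not depend on the embedding. We say that $h\in\Diff(M)$ \emph{commensurates $b$ with ratio $\chi$} if $hb^ih^{-1}=b^j$ for some nonzero integers $i,j$ with $j/i=\chi$.

\subsection{Superrigidity of Baumslag--Solitar groups}

Our main result is the following.

\begin{theorem}\label{t=main}
Let $S$ be a closed surface, and let $a,b\in\Diff(S)$ satisfy $ab^ma^{-1}=b^n$. Then there are an integer $q\ge1$ and a smooth vector field $X$ on $S$ such that
\[
b^q=\exp(qX),\qquad a_*X=\frac nm\,X,\qquad b_*X=X.
\]
\end{theorem}

Thus $b=\tau\circ\exp(X)$, where $\tau$ has finite order and commutes with the flow. For $m=1$, the theorem says that the action of the finite index subgroup $\langle a,b^q\rangle$ extends to a smooth action of $\R\rtimes\Z$. The factor $\tau$ is needed even on the circle \cite{BW}.

On the interval, a faithful $C^1$ action of $\BS(1,n)$, $n\geq 2$, without interior global fixed points is topologically conjugate to the affine one, by a theorem of Bonatti, Monteverde, Navas and Rivas \cite{BMNR}. So in dimension one, a single derivative already yields a continuous flow. In dimension two, no finite number of derivatives does.

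\begin{prop}\label{p=cr}
For all integers $n\ge2$ and $r\ge1$, there is a faithful $C^r$ action of $\BS(1,n)$ on the torus for which no continuous flow $\varphi^t$ and no $q\geq 1$ satisfy $\varphi^1=b^q$ and $a\varphi^ta^{-1}=\varphi^{nt}$.
\end{prop}

Actions of $\BS(1,n)$ on surfaces have been studied by several authors. Guelman and Liousse \cite{GL} described their rotation sets, periodic points and minimal sets. Alonso, Guelman and Xavier \cite{AGX} studied the case where $a$ is pseudo-Anosov or Anosov. McCarthy \cite{Mc} showed that the trivial action, on any closed manifold, has no faithful $C^1$ perturbation. For related solvable groups, Asaoka \cite{As} classified the actions near a conformal model, and Hurtado and Xue \cite{HX} proved global rigidity theorems on the torus in the presence of an Anosov element.

Theorem~\ref{t=main} combines two results. The first holds in every dimension.

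\begin{theorem}\label{t=flow}
Let $M$ be a closed manifold, and let $a,b\in\Diff(M)$ satisfy $ab^ma^{-1}=b^n$. If $b$ is slow, then $b=\exp(X)$ for a smooth vector field $X$. Moreover, $h_*X=\chi X$ whenever $h$ commensurates $b$ with ratio $\chi$.
\end{theorem}

\begin{theorem}\label{t=slow}
Let $S$ be a closed surface, and let $a,b\in\Diff(S)$ satisfy $ab^ma^{-1}=b^n$. Then some positive power of $b$ is slow.
\end{theorem}

The closest earlier result is due to Franks and Handel \cite{FH}. They showed that, with exceptions on the sphere and the torus, the invariant measures of a distortion element in the identity component of $\Diff(S)$ are carried by the fixed points of a power. For that power, this amounts to (S1) with $o(N)$ in place of $CN^{1-\eps}$. Our construction of $X$ needs the saving of a power of $N$, and we also have to allow $a$ to lie in any isotopy class.

We do not know whether Theorem~\ref{t=main} holds in higher dimensions, or whether $X$ is real-analytic when $a$ and $b$ are.

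\subsection{Actions of nonsolvable groups}

Farb and Franks \cite{FF} found obstructions to faithful $C^2$ actions of nonsolvable Baumslag--Solitar groups on the circle. Theorem~\ref{t=main} gives an obstruction on surfaces.

\begin{cor}\label{c=bs}
If $|m|,|n|\ge2$ and $|m|\ne|n|$, then $\BS(m,n)$ has no faithful smooth action on a closed surface.
\end{cor}

These are exactly the Baumslag--Solitar groups that are not residually finite.

The group $\SL_2(\Z[1/n])$ is an irreducible lattice in $\SL_2(\R)\times\prod_{p\mid n}\SL_2(\mathbb Q_p)$. Actions of such groups on the circle were studied by Witte and Zimmer \cite{WZ}. Since $\SL_2(\R)$ acts on surfaces in many ways, so does this lattice. It has essentially no other actions.

\begin{theorem}\label{t=sl2}
Let $n\ge2$, let $\Gamma$ be a finite index subgroup of $\SL_2(\Z[1/n])$, and let $\rho\colon\Gamma\to\Diff(S)$ be an action on a closed surface. Let $G$ be the universal covering group of $\mathrm{PSL}_2(\R)$. Then there are a smooth action $\sigma$ of $G$ on $S$, possibly trivial, and a finite index subgroup $\Gamma_0<\Gamma$, with the following property. For every $\gamma\in\Gamma_0$, we have $\rho(\gamma)=\sigma(g)$ for some $g\in G$ with the same image as $\gamma$ in $\mathrm{PSL}_2(\R)$.
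\end{theorem}

\section{Introduction to slow diffeomorphisms}\label{s=slow}

\begin{examples}
A unipotent projective transformation of $\R P^d$ is slow, since its orbits run along algebraic curves of bounded degree, which have bounded length. The time-one map of a horocycle flow is conjugate to its square, but none of its positive powers is slow. Hence Theorem~\ref{t=slow} fails in dimension three.
\end{examples}

By (S1), every periodic point of a slow diffeomorphism is fixed. It follows that the positive powers of a slow diffeomorphism are slow.

Replacing $a$ by $a^2$ or $a^{-2}$, we may assume in the proofs of Theorems~\ref{t=flow} and~\ref{t=slow} that
\begin{equation}\label{e=rel}
ab^ma^{-1}=b^n,\qquad 1\le m<n,\qquad \lambda:=n/m>1 .
\end{equation}
The identity $b^{nN+j}=b^jab^{mN}a^{-1}$ shows that $b^N$ has word length $O(\log N)$ in $a$ and $b$. Hence there is $A>0$ with
\begin{equation}\label{e=poly}
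\Lip(b^{\pm N})\le CN^A\qquad(N\ge1).
\end{equation}
We also need a standard bound for higher derivatives.

\begin{lemma}\label{l=words}
For every finite set $\mathcal S\subset\Diff(M)$ there is $K>1$ such that, for all $r\geq1$, every product $g$ of $k$ elements of $\mathcal S^{\pm1}$ satisfies $\|g\|_{C^r}\le C_rK^{rk}$.
\end{lemma}

\begin{proof}
Extend the elements of $\mathcal S^{\pm1}$ to compactly supported smooth maps of $\R^D$, with first derivatives bounded by $K_0\ge1$, and take $K>K_0$. Let $D_r(k)$ be the largest norm of the $r$th derivative of a product of $k$ of them. The chain rule and induction on $r$ give $D_r(k+1)\le K_0D_r(k)+C_rK^{rk}$, and the lemma follows.
\end{proof}

\noindent\textbf{Standing assumptions.} Until the end of Section~\ref{s=flow}, $M$ is a closed manifold of dimension $d$, the relation \eqref{e=rel} holds, and $b$ is slow.

\begin{lemma}\label{l=eta}
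If $h$ commensurates $b$, then $C^{-1}\eta\le\eta\circ h\le C\eta$.
\end{lemma}

\begin{proof}
Since $h$ is bi-Lipschitz and $b^jhx-hx=hb^ix-hx$, it is enough to show that $|b^ix-x|$ is comparable to $\eta(x)$ for each $i\ge1$. Both functions vanish exactly on $\Fix(b)$. So by compactness we may work in a chart near a fixed point $p$. With $L=Db(p)$, as $x\to p$ we have
\[
b^ix-x=\bigl(I+L+\dots+L^{i-1}+o(1)\bigr)(bx-x).
\]
The matrix $I+L+\dots+L^{i-1}$ is invertible by (S2).
\end{proof}

The next lemma plays the part that Kopell's lemma \cite{Ko} plays in dimension one.

\begin{lemma}\label{l=kopell}
Let $i\ne0$.
\begin{enumerate}
\item If $g\in\Diff(M)$ commutes with $b^i$, and $g-\id=O(\eta^R)$ for every $R$, then $g=\id$.
\item If a vector field $W$ is invariant under $b^i$, and $W=O(\eta^R)$ for every $R$, then $W=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$. By (S1), for every $N$ there is a multiple $j\in[0,N]$ of $i$ with $\eta(b^jx)\le CN^{-\eps}$. By \eqref{e=poly},
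\[
|gx-x|\le CN^A\,|gb^jx-b^jx|\le C_RN^{A-\eps R}.
\]
Take $R>A/\eps$ and let $N\to\infty$. The proof of (2) is the same.
\end{proof}

\section{The relation $ab^ma^{-1}=b^n$ where the displacement is small}

This section contains the main local estimate. It gives a flow that agrees with $b$ up to a prescribed power of the displacement. We measure errors by $\eta$, and not by the distance to $\Fix(b)$, because $b$ may be infinitely tangent to the identity.

\begin{prop}\label{p=approx}
For every $R\geq1$ there is a smooth vector field $Y=O(\eta)$, with flow $\psi^t$, such that:
\begin{enumerate}
\item $\psi^1-b=O(\eta^R)$;
\item if $h$ commensurates $b$ with ratio $\chi$, then $h_*Y-\chi Y=O(\eta^R)$, and $h\psi^t-\psi^{\chi t}h=O(\eta^R)$ uniformly for bounded $t$.
\end{enumerate}
The constants in \textup{(2)} depend on $h$.
\end{prop}

Let $\pi_x$ be the orthogonal projection of $\R^D$ onto $T_xM$. Let $L(x)$ be the endomorphism $\pi_x\circ Db(x)$ of $T_xM$.

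\begin{lemma}\label{l=eigen}
There is $c_1>0$ such that every eigenvalue $\mu$ of $L(x)$ satisfies $|\mu-1|\le C\eta(x)^{c_1}$.
\end{lemma}

\begin{proof}
By (S2) and compactness, there is $\eta_0\in(0,1)$ such that, when $\eta(x)\le\eta_0$, the eigenvalues of $L(x)$ satisfy $|\log\mu|\le1/n$. For such $x$, let $s(x)$ be the largest value of $|\log\mu|$. Differentiating $b^na=ab^m$ and using Lemma~\ref{l=eta}, we get
\[
L(ax)^n=Da(x)\,L(x)^m\,Da(x)^{-1}+O(\eta(x)).
\]
On bounded sets of $d\times d$ matrices, the spectrum is H\"older continuous with exponent $1/d$. Hence, whenever both sides are defined,
\[
s(x)\le\lambda^{-1}s(a^{-1}x)+C\eta(a^{-1}x)^{1/d}.
\]
Choose $K_1>1$ with $\eta\circ a^{-1}\le K_1\eta$. Suppose that $0<\eta(x)\le\eta_0^2$, and let $k$ be the largest integer with $K_1^k\le\eta(x)^{-1/2}$. Then $\eta(a^{-j}x)\le\eta(x)^{1/2}\le\eta_0$ for $0\le j\le k$. Iterating the last inequality gives $s(x)\le\lambda^{-k}+C\eta(x)^{1/(2d)}$, which is a bound of the required form. The remaining values of $\eta(x)$ are covered by (S2) and compactness.
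\end{proof}

Let $T$ be the operator $Tf=f\circ b$ on smooth functions.

\begin{lemma}\label{l=diff}
There is $c>0$ such that $(T-1)^jf=O(\eta^{cj})$ for every $j\geq1$ and every smooth $f$. The implied constant depends on $j$ and $f$, but $c$ does not.
\end{lemma}

\begin{proof}
Put $c=\min(c_1/2,1/(2d))$. Fix $x$, and write $\eta=\eta(x)$ and $\zeta=\eta^c$. We may assume that $\eta$ is positive and as small as we like. The spectral radius of $E=L(x)-I$ is then at most $\zeta/2$. So $\|(z-E)^{-1}\|\le C\zeta^{-d}$ for $|z|=\zeta$, and Cauchy's formula gives $\|E^i\|\le C\zeta^{i+1-d}$. The Euclidean norm on $T_xM$ defined by $|v|_*^2=\sum_{i\ge0}(2\zeta)^{-2i}|E^iv|^2$ therefore satisfies
\[
|v|\le|v|_*\le C\zeta^{1-d}|v|,\qquad |Ev|_*\le2\zeta|v|_* .
\]

Use $y\mapsto\pi_x(y-x)$ as a chart, and let $B$ be the expression of $b$ in it. Then $|B(0)|\le\eta$ and $DB(0)=L(x)$, and the higher derivatives of $B$ are bounded independently of $x$. Now measure everything in the norm $\eta^{-1/2}|\cdot|_*$. In this norm $\|DB(0)-I\|\le2\zeta$. The vector $B(0)$, and each derivative of $B$ of order at least $2$ on the unit ball, have size at most $C\zeta^{1-d}\eta^{1/2}\le C\zeta$. Thus $\|B-\id\|_{C^j}\le C\zeta$ on the unit ball, and also $\|f\|_{C^j}\le C$ there.

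For $i<j$ and any smooth function $g$ on a ball of radius at most $1$ about $0$, it follows that $\|g\circ B-g\|_{C^i}\le C\zeta\|g\|_{C^{i+1}}$, where the left side is taken on a ball whose radius is smaller by $C\zeta$. Applying this $j$ times gives $|(T-1)^jf(x)|\le C\zeta^j$.
\end{proof}

We obtain $Y$ by differentiating the polynomial that interpolates an orbit. For maps near the identity, this device was studied by Gelfreich and Vieiro \cite{GV}.

\begin{proof}[Proof of Proposition~\ref{p=approx}]
Choose an integer $p$ with $cp\ge R$, and set
\[
\ell(T)=\sum_{j=1}^p\frac{(-1)^{j+1}}{j}(T-1)^j,\qquad Y(x)=\pi_x\bigl(\ell(T)\iota(x)\bigr),
\]
where $\iota\colon M\to\R^D$ is the inclusion. Clearly $Y$ is smooth and $Y=O(\eta)$. By Gronwall's inequality, $\eta\circ\psi^t$ is comparable to $\eta$ for bounded $t$. By Lemma~\ref{l=diff},
\begin{equation}\label{e=ideal}
Q(T)f=O(\eta^R)\quad\text{for every Laurent polynomial $Q$ divisible by $(T-1)^{p+1}$.}
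\end{equation}

Fix $x$, and let $P(s)=\sum_{j=0}^p\binom sj(T-1)^j\iota(x)$, so that $P(j)=b^jx$ for $j=0,\dots,p$. By Lemma~\ref{l=diff}, $|P^{(i)}|\le C\eta(x)^{ci}$ on $[0,p]$ for all $i\ge1$. Hence, by the chain rule,
\begin{equation}\label{e=chain}
|(f\circ P)^{(p+1)}|\le C\eta(x)^R\quad\text{on }[0,p]
\end{equation}
for every smooth function $f$ on $\R^D$. Recall that a function $u$ on $[0,p]$ differs from its interpolating polynomial at $0,\dots,p$ by at most $C\sup|u^{(p+1)}|$ in the $C^1$ norm.

Extend a smooth function $f$ on $M$ to $\R^D$ so that its normal derivatives along $M$ vanish. The interpolating polynomial of $f\circ P$ has derivative $\ell(T)f(x)$ at $0$, while $(f\circ P)'(0)=Yf(x)$. So
\begin{equation}\label{e=deriv}
\ell(T)f=Yf+O(\eta^R).
\end{equation}

Suppose that $hb^i=b^jh$. Then $(\ell(T^j)f)\circ h=\ell(T^i)(f\circ h)$. Since $\ell$ is a Taylor polynomial of the logarithm, $\ell(T^i)-i\ell(T)$ is divisible by $(T-1)^{p+1}$, and likewise for $j$. By \eqref{e=ideal}, \eqref{e=deriv} and Lemma~\ref{l=eta},
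\[
j\,(Yf)\circ h=i\,Y(f\circ h)+O(\eta^R).
\]
Taking $f=\iota$ gives the first assertion of (2). The second follows from it by Gronwall's inequality.

For (1), extend $Y$ to a compactly supported vector field on $\R^D$, and put $e(s)=P'(s)-Y(P(s))$. For $j=0,\dots,p$, the vector $P'(j)$ equals $Q_j(T)\iota(x)$, where $Q_j$ is the Taylor polynomial of degree $p$ of $T^j\log T$ at $T=1$. By \eqref{e=ideal} and \eqref{e=deriv},
\[
P'(j)=\ell(T)\iota(b^jx)+O(\eta(x)^R)=Y(b^jx)+O(\eta(x)^R).
\]
Thus $e(j)=O(\eta(x)^R)$. By \eqref{e=chain}, $e^{(p+1)}$ satisfies the same bound, and hence so does $e$ on all of $[0,p]$. Gronwall's inequality gives $\psi^1(x)-P(1)=O(\eta(x)^R)$, which is (1).
\end{proof}

\section{Proof of Theorem~\ref{t=flow}}\label{s=flow}

The plan is as follows. We move each point along a path in the group on which the displacement decays exponentially, and pull $Y$ back along this path. Pulling back magnifies errors at a fixed exponential rate, whereas the errors decay at a rate that we control through $R$. The limit turns out to be $\lim\lambda^k(b_k-\id)$, where
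\[
b_k=a^{-k}ba^k .
\]
This is the formula used in \cite{BW} to compute the Szekeres vector field. Below, $Y$ and $\psi^t$ are given by Proposition~\ref{p=approx} for a large $R$. Constants may depend on $R$, but not on the point $x$.

\begin{lemma}\label{l=commute}
For each $k\geq0$, $b_k$ commutes with $b$.
\end{lemma}

\begin{proof}
We have $b_k^{n^k}=b^{m^k}$, so $g=(b_kb)^{-1}bb_k$ commutes with $b^{m^k}$. For fixed $k$, Proposition~\ref{p=approx} gives $b_k=\psi^{\lambda^{-k}}+O(\eta^R)$, and hence $g=\id+O(\eta^R)$. Since $R$ is arbitrary, Lemma~\ref{l=kopell} applies.
\end{proof}

Let $\mathcal S=\{b^iab^{-j}: 0\le i<n,\ 0\le j<m\}$. Each element of $\mathcal S$ commensurates $b$ with ratio $\lambda$. Fix $K\ge\lambda$ as in Lemma~\ref{l=words}.

\begin{lemma}\label{l=path}
There are $C,\beta>0$ with the following property. For each $x\in M$ there are elements $g_k=b^{N_k}a^k$, $k\geq0$, such that $g_0=\id$, $g_{k+1}g_k^{-1}\in\mathcal S$ and $\eta(g_kx)\le Ce^{-\beta k}$.
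\end{lemma}

\begin{proof}
For $u\in[0,1)$, put $N_k=\lfloor\lambda^ku\rfloor$. Write $N_k=ml+j$ with $0\le j<m$. Then $0\le N_{k+1}-nl<n$, and $g_{k+1}g_k^{-1}=b^{N_{k+1}-nl}ab^{-j}\in\mathcal S$. Each value of $N_k$ is taken on a set of $u$ of measure at most $\lambda^{-k}$. So (S1), applied at $a^kx$, gives $\int_0^1\eta(g_kx)\,du\le C\lambda^{-\eps k}$. The integral of $\sum_k\lambda^{\eps k/2}\eta(g_kx)$ is therefore bounded independently of $x$. Choose $u$ at which this sum is at most its integral.
\end{proof}

\begin{lemma}\label{l=limit}
The maps $\lambda^k(b_k-\id)\colon M\to\R^D$ converge uniformly to a continuous vector field $X$, which satisfies $a_*X=\lambda X$ and $b_*X=X$. There is $\alpha>0$, independent of $R$, such that for all large $R$,
\begin{equation}\label{e=XY}
X-Y=O(\eta^{\alpha R}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, take $g_k$ from Lemma~\ref{l=path}, and set
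\[
y_k=g_kx,\qquad s_k=g_{k+1}g_k^{-1},\qquad \gamma_k(t)=g_k^{-1}\psi^{\lambda^kt}(y_k).
\]
Then $\gamma_k(t)=g_{k+1}^{-1}s_k\psi^{\lambda^kt}(y_k)$ and $\gamma_{k+1}(t)=g_{k+1}^{-1}\psi^{\lambda^{k+1}t}s_k(y_k)$. Also $b_kx=g_k^{-1}b(y_k)$. For $|t|\le\lambda^{-k}$, Proposition~\ref{p=approx} therefore gives
\begin{equation}\label{e=step}
|\gamma_{k+1}(t)-\gamma_k(t)|+|\gamma_{k+1}'(0)-\gamma_k'(0)|+|\gamma_k(\lambda^{-k})-b_kx|\le CK^{2k}\eta(y_k)^R\le C\vartheta^k,
\end{equation}
where $\vartheta=K^2e^{-\beta R}$. Define $\kappa\in(0,1)$ by $K^{4\kappa}=\lambda^{1/2}$, and take $R$ so large that $\vartheta^\kappa\le\lambda^{-2}$. The vectors $\gamma_k'(0)$ converge to some $X(x)\in T_xM$.

Let $j=\lfloor\kappa k\rfloor$. Summing \eqref{e=step} from $j$ on, we get
\[
|b_kx-\gamma_j(\lambda^{-k})|+|X(x)-\gamma_j'(0)|\le C\vartheta^j\le C\lambda^{-2k}.
\]
By Lemma~\ref{l=words}, $|\gamma_j''|\le CK^{4j}\le C\lambda^{k/2}$. Taylor's formula for $\gamma_j$ now yields
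\[
|b_kx-x-\lambda^{-k}X(x)|\le C\lambda^{-3k/2}.
\]
This proves the uniform convergence. In particular, $X$ depends neither on $R$ nor on the choice of the $g_k$. The identities $ab_{k+1}=b_ka$ and $bb_k=b_kb$ give $a_*X=\lambda X$ and $b_*X=X$ in the limit.

By Lemma~\ref{l=eta}, there is $K_1$ with $\eta(y_k)\le K_1^k\eta(x)$. Taking a weighted geometric mean with the bound of Lemma~\ref{l=path}, we find $\alpha>0$, independent of $R$, with $\eta(y_k)\le Ce^{-\beta k/2}\eta(x)^\alpha$. Since $\gamma_0'(0)=Y(x)$, summing the first inequality in \eqref{e=step} gives \eqref{e=XY} when $R$ is large.
\end{proof}

\begin{lemma}
The vector field $X$ is smooth.
\end{lemma}

\begin{proof}
Fix $r\geq1$, and put $\rho_k=K^{-8k}$. Given $x$ and the elements $g_k$ for $x$, let $X_k=\lambda^k(g_k^{-1})_*Y$. By Lemma~\ref{l=words}, $\|X_k\|_{C^r}\le C\lambda^kK^{(r+1)k}K^{rk}\le CK^{4rk}$.

On the ball $B(x,\rho_k)$ we have $\eta\circ g_k\le C(e^{-\beta k}+K^{-7k})$. Since $X=\lambda^k(g_k^{-1})_*X$, it follows from \eqref{e=XY} that on this ball
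\[
|X-X_k|\le CK^{2k}\bigl(e^{-\beta k}+K^{-7k}\bigr)^{\alpha R}\le C\rho_k^{r/2},
\]
provided that $R$ is large in terms of $r$. On the same ball, in a chart, $X_k$ is within $CK^{4rk}\rho_k^r=C\rho_k^{r/2}$ of its Taylor polynomial of degree $r-1$.

Thus, on every small ball of radius $\rho$ in a chart, $X$ is within $C\rho^{r/2}$ of a polynomial of degree less than $r$. By Campanato's criterion, $X$ is then $C^s$ for all integers $s<r/2$. Indeed, let $\phi_\rho$ be the rescalings of a compactly supported smooth kernel that reproduces such polynomials. Then $X*\phi_\rho-X*\phi_{\rho/2}$ has $C^s$ norm $O(\rho^{r/2-s})$, and these terms are summable over dyadic $\rho$. Since $r$ is arbitrary, $X$ is smooth.
\end{proof}

By \eqref{e=XY} and Gronwall's inequality, $\exp(X)-\psi^1=O(\eta^{\alpha R})$. Hence $b^{-1}\exp(X)-\id=O(\eta^{R})$ for every $R$. This diffeomorphism commutes with $b$, so $b=\exp(X)$ by Lemma~\ref{l=kopell}.

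Finally, if $hb^ih^{-1}=b^j$, then $h_*X-(j/i)X$ is invariant under $b^j$. By \eqref{e=XY} and Proposition~\ref{p=approx} it is $O(\eta^R)$ for every $R$, so it vanishes by Lemma~\ref{l=kopell}. This proves Theorem~\ref{t=flow}.\qed

\section{Periodic points and winding numbers on surfaces}\label{s=wind}

We turn to Theorem~\ref{t=slow}, and no longer assume that $b$ is slow. We are free to replace $a$ and $b$ by positive powers, so we can treat each component of $S$ separately. If $S$ is not orientable, we take the orientation-preserving lifts of $a$ and $b$ to the orientation cover. They satisfy the same relation. Slowness descends from this cover, because a fixed point lifts to a periodic point.

\medskip
\noindent\textbf{Standing assumptions.} In this section and the next, $S$ is connected and oriented, with a metric of constant curvature. The diffeomorphisms $a,b$ preserve the orientation and satisfy \eqref{e=rel}.

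\subsection{Periodic points}

Elements of infinite order in a mapping class group are undistorted \cite{FLM}. Since $b^N$ has word length $O(\log N)$, we may assume that there is a smooth isotopy $I_0$ from the identity to $b$.

We shall use twice the following fact:
\begin{equation}\label{e=unit}
\text{no element of $\mathrm{GL}_r(\Z)$ has an eigenvalue of modulus $\lambda$.}
\end{equation}
Indeed, for an eigenvalue $\mu$ the number $\mu\bar\mu$ is an algebraic unit, and $\lambda^2$ is not one.

Suppose that $S$ has positive genus. Let $\tilde b$ be the lift of $b$ to the universal cover $\tilde S$ determined by $I_0$, and let $\tilde a$ be any lift of $a$. We may assume that
\begin{equation}\label{e=lift}
\tilde a\tilde b^m\tilde a^{-1}=\tilde b^n .
\end{equation}
To see this, note that both sides commute with the deck group, so they differ by a central element. This settles the case of genus at least two. On the torus, $\tilde a\tilde b^m\tilde a^{-1}=\tilde b^n+w$ with $w\in\Z^2$. Let $a_\#$ denote the action of $a$ on homology. By \eqref{e=unit}, there are $q\geq1$ and $u\in\Z^2$ with $(n-ma_\#)u=qw$. We replace $\tilde b$ by $\tilde b^q+u$, and change $I_0$ accordingly.

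Under additional hypotheses, versions of the next lemma appear in \cite{FH,GL} and, for the derivative on the sphere, in \cite{Co}. We use the following theorem of Le Calvez.

\begin{theorem}[\cite{LC2}]\label{t=link}
Let $x$ be a periodic point, of period at least $2$, of an orientation-preserving homeomorphism of $\R^2$. Then there is a fixed point $p$ such that the rotation number of $x$ in the annulus $\R^2\setminus\{p\}$ is nonzero in $\R/\Z$.
\end{theorem}

\begin{lemma}\label{l=per}
After replacing $b$ by a power, $\Per(b)=\Fix(b)$ and \textup{(S2)} holds. In positive genus, every lift of a fixed point is fixed by $\tilde b$.
\end{lemma}

\begin{proof}
The set $\Per(b)$ is invariant under $a^{\pm1}$. We use repeatedly that a bounded function $\nu$ on an invariant set, with $\nu\circ a=\lambda^{-1}\nu$, must vanish.

\emph{Positive genus.} If $b^Nx=x$, then $\tilde b^N\tilde x=g\tilde x$ for a deck transformation $g$. Put $\nu(x)=j/N$ if $g$ is the $j$th power of a primitive element, with $j\geq1$, and $\nu(x)=0$ if $g=1$. This is independent of $N$. It is bounded, because $g$ moves points by at least $j$ times the systole. By \eqref{e=lift}, $\nu\circ a=\lambda^{-1}\nu$. So $\nu=0$: each lift of a periodic point is periodic, with the same period.

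Fix a unit vector field on $\tilde S$ with bounded covariant derivative: a constant field in the Euclidean plane, or the vertical field in the upper half-plane. For $x\neq y$ in $\tilde S$, consider the angle at $x$ between this field and the geodesic to $y$. When $x$ and $y$ follow the lifted isotopy, this angle changes at a bounded rate, because the velocity field of the isotopy is bounded in the $C^1$ norm. For periodic $x\ne y$, let $\mathrm{lk}(x,y)$ be the mean number of turns per iterate. This is a bounded function.

The number of turns of a closed path of pairs is a homological invariant, and it is preserved by $\tilde a$. Moreover, the lifts of the isotopies $aI_0^ma^{-1}$ and $I_0^n$ produce the same change of angle. Indeed, by \eqref{e=lift} the difference is an integer number of turns; it depends continuously on $(x,y)$, and it is zero when $x$ and $y$ are far apart. Hence $\mathrm{lk}(\tilde ax,\tilde ay)=\lambda^{-1}\mathrm{lk}(x,y)$, and so $\mathrm{lk}=0$. Theorem~\ref{t=link} now shows that every periodic point is fixed.

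Letting $y$ tend to $x$, we see that the same assertions hold for the angle of a tangent direction. So the real rotation number of $D\tilde b(p)$ on directions, as determined by the isotopy, vanishes at each fixed point $p$. Thus $Db(p)$ has a positive eigenvalue. Its determinant is positive, and its eigenvalues have modulus $1$ by \eqref{e=poly}. Hence it is unipotent.

\emph{The sphere, with at least three periodic points.} We may assume that $b$ has three fixed points. For four distinct points, consider the argument of the cross-ratio
\[
\frac{(x-p)(y-q)}{(x-q)(y-p)} .
\]
It changes at a bounded rate along the isotopy. To see this, rotate the sphere so that the four points are at a definite distance from $\infty$. The logarithmic derivative of the cross-ratio is then a signed sum of four difference quotients of the velocity field. The total change of argument does not depend on the isotopy, since $\pi_1\Diff(S^2)$ is finite. As before, the mean number of turns is a bounded function on quadruples of distinct periodic points, and $a$ divides it by $\lambda$. So it vanishes.

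If $p,q,y$ are fixed, this number reduces modulo $1$ to the rotation number of $x$ in $S\setminus\{p,q\}$. Theorem~\ref{t=link}, applied in $S\setminus\{q\}$, shows that every periodic point is fixed. Replacing $x$ by a tangent direction at $p$ gives (S2), as in the first case.

\emph{The sphere, with at most two periodic points.} We may assume that $a$ and $b$ fix each periodic point $p$. Then $Db(p)^m$ and $Db(p)^n$ are conjugate, so the eigenvalues of $Db(p)$ are roots of unity. A further power of $b$ satisfies (S2).
\end{proof}

From now on $b$ is as in Lemma~\ref{l=per}, and $F=\Fix(b)$. Note that $aF=F$.

\subsection{Winding numbers}

Let $I$ be an isotopy from the identity to a homeomorphism $f$ of $S$, and let $Z$ be the set of points that it fixes at all times. We write $I^N(x)$ for the trajectory from $x$ to $f^N(x)$. The isotopy is \emph{maximal} if no fixed point of $f$ outside $Z$ has a trajectory that is contractible in $S\setminus Z$. We need two known results.

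\begin{theorem}[B\'eguin--Crovisier--Le Roux {\cite[Corollary 1.3]{BCL}}]\label{t=bcl}
Given an isotopy from the identity to $f$ that fixes a closed set $Z_0$, there is a maximal isotopy to $f$ that fixes $Z_0$, and whose trajectories in $S\setminus Z_0$ are homotopic there to the given ones.
\end{theorem}

\begin{theorem}[Le Calvez \cite{LC1}]\label{t=fol}
For every maximal isotopy there is an oriented topological foliation of $S\setminus Z$ such that each trajectory in $S\setminus Z$ is homotopic there, with fixed endpoints, to a path positively transverse to the foliation.
\end{theorem}

In positive genus we apply Theorem~\ref{t=bcl} to $I_0$. On the sphere, we first modify $I_0$ by a loop of M\"obius transformations. If $F$ has at least three points, we arrange that $I_0$ fixes three of them. If $F=\{p,q\}$, we arrange that it fixes both, and that the real rotation number of $Db(p)$ is zero. Let $I$ be the resulting maximal isotopy, and let $Z\subset F$ be its fixed set.

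Let $\pi\colon S'\to S$ be the finite cover given by the kernel of $\pi_1S\to H_1(S;\Z/2)$. Its purpose will appear in the proof of Proposition~\ref{p=dual}. The maps $\tilde a$ and $\tilde b$ descend to $S'$, and $I$ lifts to $S'$; we keep the names $a$, $b$ and $I$. On the sphere, $S'=S$. Put $F'=\pi^{-1}F$ and $Z'=\pi^{-1}Z$. The relation \eqref{e=rel} holds on $S'$, and the points of $F'$ are fixed by $b$, with trajectories contractible in $S'$.

Let $G_p$ be the Green function of $S'$ with pole $p$. For $p\ne q$, the form $\omega_{p,q}=*d(G_p-G_q)$ is closed on $S'\setminus\{p,q\}$. Its periods around $p$ and $q$ are $1$ and $-1$, and
\begin{equation}\label{e=tame}
|\omega_{p,q}(x)|\le C/\dist(x,\{p,q\}),
\end{equation}
with $C$ independent of $p$ and $q$.

\begin{prop}\label{p=wind}
There are $\theta\in(0,1)$ and $C>0$ such that, for all $N\geq1$ and $x\in S'$:
\begin{enumerate}
\item $\bigl|\int_{I^N(x)}\xi\bigr|\le CN^\theta\|\xi\|$ for every harmonic $1$--form $\xi$ on $S'$;
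\item $\bigl|\int_{I^N(x)}\omega_{p,q}\bigr|\le CN^\theta(1+L)$ for all distinct $p,q\in Z'$ and all $L\ge0$ with $\dist(x,\{p,q\})\ge e^{-L}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On the sphere there is nothing to prove, and we take $\theta=1/2$. Otherwise, integration of harmonic forms from a base point defines a map $\Phi\colon\tilde S\to H_1(S';\R)$. The difference $\Phi\circ\tilde a-a_\#\Phi$ descends to $S'$, so it is bounded. Put $\phi_N=\Phi\circ\tilde b^N-\Phi$. Then $\phi_{N+1}-\phi_N$ is uniformly bounded, and \eqref{e=lift} gives
\[
\phi_{nN}\circ\tilde a=a_\#\phi_{mN}+O(1).
\]
By \eqref{e=unit}, there are an invariant splitting $H_1(S';\R)=E^-\oplus E^+$, numbers $1<\lambda_-<\lambda<\lambda_+$, and a norm for which $\|a_\#|_{E^-}\|\le\lambda_-$ and $\|a_\#^{-1}|_{E^+}\|\le\lambda_+^{-1}$. For real $t\ge1$, let $o^\pm(t)$ be the supremum norm of the $E^\pm$ component of $\phi_{\lfloor t\rfloor}$. Then
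\[
o^-(\lambda t)\le\lambda_-o^-(t)+C,\qquad o^+(t)\le\lambda_+^{-1}o^+(\lambda t)+C .
\]
The first inequality gives $o^-(t)\le Ct^\theta$, with $\theta=\log\lambda_-/\log\lambda$. Since $o^+(t)\le Ct$, iterating the second shows that $o^+$ is bounded.

(2) For now, let $P=\{p,q\}$ be any pair in the $a$--invariant set $F'$. All constants will be independent of $P$. Write $S'(P,L)=\{x:\dist(x,P)\ge e^{-L}\}$.

We begin with an observation. Suppose that a closed form on $S'\setminus P$ obeys a bound as in \eqref{e=tame} and has zero periods around $p$ and $q$. Then it equals $\xi+du$, where $\xi$ is harmonic, $\|\xi\|\le C$, and the oscillation of $u$ on $S'(P,L)$ is at most $C(1+L)$. The bound on $\xi$ holds because a fixed basis of $H_1(S')$ can be represented by loops of bounded length at a definite distance from $P$. For the bound on $u$, we may assume that $L$ is large. Join two points of $S'(P,L)$ by a minimizing geodesic, with detours along the boundary of $S'(P,L)$. The integral of $1/\dist(\cdot,P)$ along this path is at most $C(1+L)$.

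Next, the form $b^*\omega_{p,q}-\omega_{p,q}$ is exact on $S'\setminus P$. Indeed, the cylinder that the isotopy $(I_t)$ sweeps out from a loop $\gamma$ covers $p$ with degree equal, up to sign, to the intersection number of $\gamma$ with the loop $t\mapsto I_t^{-1}(p)$. This loop is contractible, and the same holds for $q$. So we can write
\[
(b^N)^*\omega_{p,q}-\omega_{p,q}=df_N^P,\qquad f_N^P=\sum_{j<N}f_1^P\circ b^j .
\]
Let $W(t,L)$ be the supremum, over all $P$, of the oscillation of $f^P_{\lfloor t\rfloor}$ on $S'(P,L)$. The observation applies to $df_1^P$, and gives $W(t,L)\le C(1+L)$ for $1\le t\le\lambda$.

The observation also lets us write $a^*\omega_{ap,aq}=\omega_{p,q}+\xi+du$. From $b^{nN}a=ab^{mN}$ we obtain
\[
f^{aP}_{nN}(ax)=f^P_{mN}(x)+\int_{I^{mN}(x)}\xi+u(b^{mN}x)-u(x)+\text{const}.
\]
The map $a^{-1}$ sends $S'(aP,L)$ into $S'(P,L+C)$. By \eqref{e=poly}, $b^j$ sends $S'(P,L)$ into $S'(P,L+A\log j+C)$. Write $\lfloor\lambda t\rfloor=nN+j$ with $0\le j<n$, so that $mN=t+O(1)$. Using part (1), and the bound on $f_1$ for the boundedly many remaining terms, we get
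\[
W(\lambda t,L)\le W(t,L+C)+C(t^\theta+L)\qquad(t\ge1).
\]
Iterating $\lfloor\log_\lambda t\rfloor$ times gives $W(t,L)\le Ct^\theta(1+L)$.

Now let $P\subset Z'$. The function $x\mapsto\int_{I^N(x)}\omega_{p,q}$ equals $f_N^P$ up to a constant, and it vanishes on $Z'\setminus P$. If $Z'$ has at least three points, fix three of them. One of the three is at a definite distance from $P$, and (2) follows.

If $Z'$ has exactly two points, then $S$ is the sphere and $F=\{p,q\}$. Blow up $p$ and $q$ to get a closed annulus, and lift $a$ and $b$ to its universal cover, using $I$ for $b$. The lift of $b$ has a fixed point on the boundary over $p$. Hence so do the two sides of the lifted relation, and they are therefore equal. Both lifts change the angular coordinate by a bounded amount. So the integral in (2) is bounded by a constant times the word length of $b^N$, which is $O(\log N)$.
\end{proof}

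\section{Proof of Theorems~\ref{t=slow} and \ref{t=main}}

If (S1) fails, some orbit returns very often to a small disc that is disjoint from its image. We show that these returns force the orbit to wind around a pair of fixed points more than Proposition~\ref{p=wind} allows.

\subsection{Returns to a free disc}

Let $D\subset S$ be a smooth closed disc with $b(D)\cap D=\emptyset$, and let $D'\subset S'$ be a lift of $D$. A \emph{return} is a pair $(x,T)$, with $T\ge1$, such that $x$ and $b^Tx$ lie in the interior of $D'$. Its \emph{loop} is the path $I^T(x)$, closed up inside $D'$. The free homotopy class of this loop in $S'\setminus Z'$ is well defined, and does not change when $x$ is moved slightly.

\begin{prop}\label{p=dual}
Let $\gamma_1,\dots,\gamma_J$ be loops of returns, with $J\geq1$. Suppose that $w_1,\dots,w_J>0$ satisfy $\sum w_i[\gamma_i]=0$ in $H_1(S';\R)$. Then there are distinct $p,q\in Z'$ such that
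\[
\Bigl|\sum_iw_i\int_{\gamma_i}\omega_{p,q}\Bigr|\ge\max_iw_i .
\]
\end{prop}

On the sphere this is essentially Le Calvez's argument with the dual function of a transverse loop \cite{LC1}. In higher genus, the extrema of the dual function could lie on closed leaves instead of singular points. We exclude this using the cover $S'$ and a heteroclinic cycle.

\begin{proof}
First, it cannot happen that $S$ is a torus and $Z=\emptyset$. In that case $\tilde b$ has no fixed point. But the equation $\sum w_i[\gamma_i]=0$ has a solution in positive integers. This produces a cyclic sequence of lifts of the interior of $D$, each of which has a forward image that meets the next. By Franks's lemma on periodic chains of free discs \cite[Proposition 1.3]{Fr}, $\tilde b$ has a fixed point, a contradiction.

\emph{Step 1: a perturbation.} Let $(x_i,T_i)$ be the returns, and identify $D'$ with $D$. The disc $D$ contains no periodic point. So after moving the $x_i$ slightly, we may assume that the points $b^jx_i\in S$, for $1\le i\le J$ and $0\le j\le T_i$, are distinct and do not lie on $\partial D$. Choose coordinate squares $Q_i=[-2,2]^2$ centered at $x_i$, so small that the sets $b^jQ_i$ are pairwise disjoint and miss $\partial D$. In $Q_i$, put
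\[
Q_i^0=[-1,1]^2,\qquad H_i(y,z)=(2y,z/2),\qquad u_i=(2,0),\qquad s_i=(0,1).
\]
Take a homeomorphism $h$ of $S$, supported in $D$, such that
\[
h=H_i\circ b^{-T_i}\text{ on }b^{T_i}Q_i^0,\qquad h=\id\text{ on }b^jQ_i\ \ (0<j<T_i),\qquad h(b^{T_i}u_i)=s_{i+1},
\]
with indices modulo $J$. It exists because, inside $D$, we have prescribed orientation-preserving smooth embeddings of finitely many disjoint discs and points, with disjoint images.

Let $f=h\circ b$. Then $f^{T_i}=H_i$ on $Q_i^0$, and $f^{T_i}(u_i)=s_{i+1}$. So $x_i$ is periodic for $f$, and the orbit of $u_i$ is heteroclinic from the orbit of $x_i$ to that of $x_{i+1}$. Follow $I$ by an isotopy from the identity to $h$ supported in $D$. Since $b(D)\cap D=\emptyset$, the maps $f$ and $b$ have the same fixed points, with the same trajectories. So the new isotopy is maximal, with fixed set $Z$.

Take a foliation as in Theorem~\ref{t=fol}, and lift it and the isotopy to $S'$. The trajectory of length $T_i$ of $u_i$, or of a point of $Q_i^0$, closes up in $D'$ to a loop homotopic to $\gamma_i$ in $S'\setminus Z'$. In particular, $\gamma_i$ is homotopic to a positively transverse loop $\Gamma_i$ through $x_i$.

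\emph{Step 2: closed leaves.} Let $\ell$ be a closed leaf in $S$, and put $\ell'=\pi^{-1}\ell$. We claim that all the $\Gamma_i$ lie in one component of $S'\setminus\ell'$.

All crossings of $\ell'$ by positively transverse paths have the same sign. Since $\sum w_i[\Gamma_i]=0$, no $\Gamma_i$ meets $\ell'$. For large $k$, join $x_i$ to $(2^{-k},0)\in Q_i$ by a short arc missing $\ell'$. Continue along a positively transverse path homotopic to the heteroclinic trajectory, as far as $(0,2^{-k})\in Q_{i+1}$, and then along a short arc missing $\ell'$ to $x_{i+1}$. Together these paths form a loop whose homology class is a combination of the $[\Gamma_i]$. Its intersection number with $\ell'$ is zero, so it misses $\ell'$. This proves the claim.

\emph{Step 3: the dual function.} Since $\sum w_i\Gamma_i$ is a boundary, there is a locally constant function $\delta$ on $S'\setminus\bigcup\Gamma_i$ that increases by $w_i$ each time a leaf crosses $\Gamma_i$. Every point of $\bigcup\Gamma_i$ has a flow box, with leaves pointing upward, in which the loops appear as finitely many graphs of continuous functions, all passing through that point. In such a box $\delta$ takes finitely many values, and the largest is taken exactly above all the graphs.

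It follows that $\delta$ attains a maximum and a minimum, which differ by at least $\max w_i$. It also follows that the closure of a component $U$ of the set where $\delta$ is maximal is a compact surface. Its boundary is nonempty, lies in $\bigcup\Gamma_i$, and is transverse to the foliation.

Suppose that $U$ misses $Z'$. Then $\overline U$ is an annulus by the Poincar\'e--Hopf theorem, and it contains a closed leaf by the Poincar\'e--Bendixson theorem. Let $\ell$ be the projection of this leaf to $S$. The components of $\ell'$ that meet $\overline U$ lie in $U$. They are essential in $U$, since a disc bounded by a leaf contains a singular point.

Take an arc across $\overline U$ that crosses each of these components once. By Step 2 it can be closed up in $S'\setminus\ell'$. Every loop in $S'$ has even intersection number with $\ell'$, by the definition of $S'$. So $U$ contains at least two components of $\ell'$, and two consecutive ones bound an annulus that is a component of $S'\setminus\ell'$. This annulus covers a component of $S\setminus\ell$ of Euler characteristic zero. Hence $S$ is a torus, and this component is all of $S\setminus\ell$. But then $Z=\emptyset$, which we have excluded.

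So $\delta$ attains its maximum at some $p\in Z'$, and likewise its minimum at some $q\in Z'$. The class of $\omega_{p,q}$ is dual to an arc from $q$ to $p$, up to a harmonic form, and harmonic forms vanish on $\sum w_i\Gamma_i$. Therefore $\sum w_i\int_{\gamma_i}\omega_{p,q}=\pm(\delta(p)-\delta(q))$.
\end{proof}

\subsection{Balancing the homology classes}

The loops along an actual orbit need not add up to zero in homology. The next lemma shows that a small change of weights corrects this.

\begin{lemma}\label{l=balance}
Given $r\ge0$ and $\theta\in(0,1)$, there is $\sigma\in(0,1]$ with the following property. Suppose that $v_1,\dots,v_J\in\Z^r$ and $T_1,\dots,T_J\geq1$ satisfy
\[
\sum T_i\le N,\qquad |v_i|\le C_0T_i^\theta,\qquad \Bigl|\sum v_i\Bigr|\le C_0N^\theta .
\]
Then there are $w_i\in[0,1]$ with $\sum w_iv_i=0$ and $\sum(1-w_i)\le CN^{1-\sigma}$, where $C$ depends only on $r$, $\theta$ and $C_0$.
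\end{lemma}

\begin{proof}
Among the solutions of $\sum w_iv_i=0$ in $[0,1]^J$, take one that maximizes $\sum w_i$. Put $u_i=1-w_i$, and from now on consider only indices with $u_i>0$. By maximality, $0$ is not in the convex hull of the corresponding $v_i$. Also $|\sum u_iv_i|\le C_0N^\theta$. For any set of indices, H\"older's inequality gives
\begin{equation}\label{e=holder}
\sum u_iT_i^\theta\le\Bigl(\sum u_i\Bigr)^{1-\theta}N^\theta .
\end{equation}

We show by downward induction on $j$ that there is a subspace $E$ of dimension at most $j$ with $\sum_{v_i\notin E}u_i\le CN^{1-\sigma_j}$. Here $\sigma_r=1$ and $\sigma_{j-1}=(1-\theta)\sigma_j/(r+1)$. The case $j=r$ is trivial. The case $j=0$ proves the lemma, since no $v_i$ under consideration is zero.

Let $E$ be given for $j$; we may assume that $E\ne0$. Put $\tau=(1-\theta)\sigma_j$ and $H=N^{\tau/(r+1)}$. By \eqref{e=holder}, $|\sum_{v_i\in E}u_iv_i|\le CN^{1-\tau}$. Choose a linear form $\phi$ of norm one on $E$ that is nonnegative on the $v_i\in E$. Then
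\[
\sum_{v_i\in E}u_i\phi(v_i)\le CN^{1-\tau}.
\]
Let $E'$ be the span of those $v_i\in E$ with $T_i\le H$ and $\phi(v_i)\le cH^{-r}$. If the constant $c$ is small, then $E'\ne E$. Indeed, put $e=\dim E$. Any $e$ independent integer vectors span a parallelepiped of volume at least $1$, whereas $e$ of these vectors span one of volume at most $e\,cH^{-r}(C_0H)^{e-1}<1$.

At most $N/H$ indices have $T_i>H$. The indices with $v_i\in E$ and $\phi(v_i)>cH^{-r}$ contribute at most $CN^{1-\tau}H^r=CN/H$ to $\sum u_i$. Since $N/H=N^{1-\sigma_{j-1}}$, the subspace $E'$ serves for $j-1$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{t=slow}]
Lemma~\ref{l=per} gives (S2). Let $\theta$ be as in Proposition~\ref{p=wind}, and let $\sigma$ be given by Lemma~\ref{l=balance} for $r=\dim H_1(S';\R)$. Let $A$ be an exponent for \eqref{e=poly} on $S'$. Fix $\eps>0$ with
\[
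(8A+7)\eps<(1-\theta)\sigma .
\]
We claim that, for all large $N$ and all $x\in S$, fewer than $N^{1-\eps}$ of the points $x,\dots,b^{N-1}x$ satisfy $\eta\ge N^{-\eps}$. This implies (S1).

Suppose that the claim fails for a large $N$, and lift the orbit to $S'$. Put $\rho=c_0N^{-\eps}$. Here the constant $c_0$ is so small that a closed ball of radius $4\rho$ in $S$, centered at a point with $\eta\ge N^{-\eps}$, is a disc disjoint from its image. The surface $S'$ is covered by $O(N^{2\eps})$ sets of diameter $\rho$. So there are a point $z\in S'$ with $\eta(\pi z)\ge N^{-\eps}$, and times $0\le t_0<\dots<t_J<N$ at which the lifted orbit is in $B(z,\rho)$, with $J\ge C^{-1}N^{1-3\eps}$.

Let $D'=B(z,4\rho)$; it misses $Z'$. Let $\gamma_i$ be the loop of the return from time $t_{i-1}$ to time $t_i$, and put $T_i=t_i-t_{i-1}$. The sum $\sum\gamma_i$ is homologous in $S'\setminus Z'$ to the loop of the return from $t_0$ to $t_J$. We close all these loops by geodesics in $B(z,\rho)$, along which the integrals of the forms $\omega_{p,q}$ are bounded, by \eqref{e=tame}. By Proposition~\ref{p=wind}(2), for all distinct $p,q\in Z'$,
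\[
\Bigl|\int_{\gamma_i}\omega_{p,q}\Bigr|\le CT_i^\theta\log N,\qquad \Bigl|\sum_i\int_{\gamma_i}\omega_{p,q}\Bigr|\le CN^\theta\log N .
\]
By Proposition~\ref{p=wind}(1), Lemma~\ref{l=balance} applies to the classes $v_i=[\gamma_i]\in H_1(S';\Z)$. For the resulting weights, \eqref{e=holder} gives
\begin{equation}\label{e=upper}
\Bigl|\sum_iw_i\int_{\gamma_i}\omega_{p,q}\Bigr|\le CN^{1-(1-\theta)\sigma}\log N .
\end{equation}

Put $H=N^{4\eps}$. The returns with $T_i\le H$ have total weight at least
\[
J-N/H-CN^{1-\sigma}\ge C^{-1}N^{1-3\eps}.
\]
By \eqref{e=poly}, we can divide $B(z,\rho)$ into $O(H^{2A})$ cells so small that, for $T\le H$, the image under $b^T$ of a geodesic segment joining two points of one cell has length less than $\rho$. Suppose that two returns start in the same cell and have the same length $T\le H$. Then the segment joining their initial points and its image under $b^T$ both lie in $D'$. Moving this segment by the isotopy shows that their loops are homotopic in $S'\setminus Z'$.

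So the returns with $T_i\le H$ fall into $O(H^{2A+1})$ homotopy classes. One class has total weight at least $C^{-1}N^{1-(8A+7)\eps}$. Replace the loops in this class by a single one carrying their total weight, and discard the loops of weight zero. Proposition~\ref{p=dual} now gives $p,q\in Z'$ for which the left side of \eqref{e=upper} is at least $C^{-1}N^{1-(8A+7)\eps}$. For large $N$, this contradicts the choice of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t=main}]
Return to the original $S$, $a$ and $b$. By Theorem~\ref{t=slow}, some $b^q$ is slow. It is commensurated by $a$ with ratio $n/m$ and by $b$ with ratio $1$. Apply Theorem~\ref{t=flow} to $a$ and $b^q$, and divide the resulting vector field by $q$.
\end{proof}

\section{Proof of Proposition~\ref{p=cr}}

Let $\phi(y)=1-\cos2\pi y$, and define diffeomorphisms of $\R^2$ by
\[
a(y,z)=(ny,\,z+\phi(y)),\qquad b(y,z)=(y+1,\,z).
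\]
Since $\phi$ has period $1$, we have $ab=b^na$. The action is faithful, because it is so on the first coordinate. Put $P(y)=(1+y^2)^{r+1}$ and $w=z/P(y)$. In the coordinates $(y,w)$,
\[
a(y,w)=\Bigl(ny,\ \frac{P(y)}{P(ny)}\,w+\frac{\phi(y)}{P(ny)}\Bigr),\qquad b(y,w)=\Bigl(y+1,\ \frac{P(y)}{P(y+1)}\,w\Bigr).
\]
The coefficients of $w$ extend to positive analytic functions on $\R P^1$. In the coordinate $u=1/y$, the term $\phi(y)/P(ny)$ is an analytic function times $u^{2r+2}\phi(1/u)$, so it is $C^r$. Hence the action extends to a $C^r$ action on $\R P^1\times\R P^1$.

If there were a flow as in the statement, then $a^{-k}b^qa^k=\varphi^{n^{-k}}$ would converge pointwise to the identity. But in the coordinates $(y,z)$,
\[
a^{-k}b^qa^k(0,0)=\Bigl(qn^{-k},\ -\sum_{i=1}^k\phi(qn^{-i})\Bigr).
\]
The terms of the sum are nonnegative and not all zero, so this does not tend to $(0,0)$.\qed

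\section{Proof of Corollary~\ref{c=bs} and Theorem~\ref{t=sl2}}

\begin{proof}[Proof of Corollary~\ref{c=bs}]
Let $q$ and $X$ be given by Theorem~\ref{t=main}. Every element of the group multiplies $X$ by a scalar. So every conjugate of $b$ preserves $X$, and commutes with $b^q$ in $\Diff(S)$.

This is false in $\BS(m,n)$. Since $q(n/m)^k$ cannot be an integer for all $k\in\Z$, the element $b^q$ does not lie in every conjugate of $\langle b\rangle$. So it moves some vertex $v$ of the Bass--Serre tree. If it commuted with the stabilizer of $v$, then this stabilizer would fix $b^qv$, and hence an edge at $v$. But the edge stabilizers have index $|m|\ge2$ or $|n|\ge2$ in it.
\end{proof}

We use three known properties of $\Lambda=\SL_2(\Z[1/n])$. Every element is a product of a bounded number of upper and lower unipotent matrices in $\Lambda$ \cite{MRS}. Every noncentral normal subgroup has finite index. Every finite-dimensional real representation agrees on a finite index subgroup with a rational representation of $\SL_2(\R)$. For the last two, see \cite{Se} and \cite[Chapter VIII]{Ma}.

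\begin{proof}[Proof of Theorem~\ref{t=sl2}]
Inducing the action replaces $S$ by finitely many copies of itself, each of which is preserved by any action of $G$. So we may assume that $\Gamma=\Lambda$. Let $u(t)=\exp(te)$ be the upper unipotent matrix with entry $t$, and let $a=\rho(\mathrm{diag}(n,1/n))$. Theorem~\ref{t=main} gives $q$ and $X$ with $a_*X=n^2X$ and $\rho(u(q))=\exp(qX)$. Conjugating by powers of $a$, we find that
\[
\rho(u(t))=\exp(tX)\qquad\text{for all }t\in q\Z[1/n].
\]
Let $\Lambda_0$ be the normal closure of these $u(t)$. It has finite index in $\Lambda$.

Let $E$ be the space of smooth vector fields that lie in a finite-dimensional $a_*$--invariant subspace. The eigenvalues of $a_*$ on $E\otimes\mathbb C$ have moduli between $\|Da^{-1}\|_\infty^{-1}$ and $\|Da\|_\infty$. The operator $\ad X$ sends the generalized eigenspace of $\mu$ to that of $n^2\mu$, so it is nilpotent on $E$. Hence, for $W\in E$, the field $\exp(tX)_*W$ is a polynomial in $t$ with coefficients in $E$.

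The maps $\rho(u(t))\exp(-tX)$, for $t\in\Z[1/n]$, form a finite group normalized by $a$. This group commutes with a power of $a$, and so preserves $E$. Thus the orbit of any $W\in E$ under the upper unipotent subgroup spans a finite-dimensional subspace of $E$. The same argument applies to the lower unipotent subgroup, with $a^{-1}$ in place of $a$. By bounded generation, the span $\mathfrak g$ of the fields $X_\gamma=\rho(\gamma)_*X$, $\gamma\in\Lambda$, is a finite-dimensional subspace of $E$. It is invariant under $\exp(tX_\gamma)$ for a dense set of $t$, and hence for all $t$. So $\mathfrak g$ is a Lie algebra.

On a finite index subgroup $\Gamma_0<\Lambda_0$, the representation of $\Lambda$ on $\mathfrak g$ agrees with a rational representation $\Pi$ of $\SL_2(\R)$. Taking logarithms of unipotent operators gives $\ad X_\gamma=-d\Pi(\Ad_\gamma e)$. Hence $\ad\mathfrak g=d\Pi(\mathfrak{sl}_2(\R))$.

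It follows that $\Pi$ is trivial on $\mathfrak g/[\mathfrak g,\mathfrak g]$, so a positive power of $a$ acts trivially there. Since $a_*X=n^2X$, we get $X\in[\mathfrak g,\mathfrak g]$, and so $\mathfrak g$ is perfect. If $\mathfrak g=0$, then $\rho$ is trivial on $\Lambda_0$, and we are done. Otherwise $\mathfrak g$ is a perfect central extension of $\mathfrak{sl}_2(\R)$, and is therefore isomorphic to it.

Since $S$ is compact, $\mathfrak g$ integrates to a smooth action $\sigma$ of $G$, which induces the representation $\Pi$ on $\mathfrak g$. The group $\sigma(G)$ contains the flows of all the $X_\gamma$, so it contains $\rho(\Lambda_0)$. If $\gamma\in\Gamma_0$ and $\rho(\gamma)=\sigma(g)$, then $\gamma$ and $g$ have the same adjoint action on $\mathfrak{sl}_2(\R)$. Hence they have the same image in $\mathrm{PSL}_2(\R)$.
\end{proof}

\begin{thebibliography}{BMNR}

\bibitem[AGX]{AGX} J Alonso, N Guelman, J Xavier, \emph{Actions of solvable Baumslag--Solitar groups on surfaces with (pseudo)-Anosov elements}, Discrete Contin. Dyn. Syst. 35 (2015) 1817--1827

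\bibitem[As]{As} M Asaoka, \emph{Rigidity of certain solvable actions on the sphere}, Geom. Topol. 16 (2012) 1835--1857

\bibitem[BCL]{BCL} F B\'eguin, S Crovisier, F Le Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. 22 (2020) 1971--2046

\bibitem[BMNR]{BMNR} C Bonatti, I Monteverde, A Navas, C Rivas, \emph{Rigidity for $C^1$ actions on the interval arising from hyperbolicity I: solvable groups}, Math. Z. 286 (2017) 919--949

\bibitem[BW]{BW} L Burslem, A Wilkinson, \emph{Global rigidity of solvable group actions on $S^1$}, Geom. Topol. 8 (2004) 877--924

\bibitem[Co]{Co} J Conejeros, \emph{Distortion elements in group of diffeomorphisms of the 2-sphere}, arXiv:2012.03708

\bibitem[FF]{FF} B Farb, J Franks, \emph{Groups of homeomorphisms of one-manifolds, I: actions of nonlinear groups}, arXiv:math/0107085

\bibitem[FLM]{FLM} B Farb, A Lubotzky, Y Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001) 581--597

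\bibitem[Fr]{Fr} J Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988) 139--151

\bibitem[FH]{FH} J Franks, M Handel, \emph{Distortion elements in group actions on surfaces}, Duke Math. J. 131 (2006) 441--468

\bibitem[GV]{GV} V Gelfreich, A Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity 31 (2018) 4263--4289

\bibitem[GL]{GL} N Guelman, I Liousse, \emph{Actions of Baumslag--Solitar groups on surfaces}, Discrete Contin. Dyn. Syst. 33 (2013) 1945--1964

\bibitem[HX]{HX} S Hurtado, J Xue, \emph{Global rigidity of some abelian-by-cyclic group actions on $\mathbb T^2$}, Geom. Topol. 25 (2021) 3133--3178

\bibitem[Ko]{Ko} N Kopell, \emph{Commuting diffeomorphisms}, in: Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc. (1970) 165--184

\bibitem[LC1]{LC1} P Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. Inst. Hautes \'Etudes Sci. 102 (2005) 1--98

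\bibitem[LC2]{LC2} P Le Calvez, \emph{Pourquoi les points p\'eriodiques des hom\'eomorphismes du plan tournent-ils autour de certains points fixes?}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008) 141--176

\bibitem[Ma]{Ma} G\,A Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991)

\bibitem[Mc]{Mc} A McCarthy, \emph{Rigidity of trivial actions of abelian-by-cyclic groups}, Proc. Amer. Math. Soc. 138 (2010) 1395--1403

\bibitem[MRS]{MRS} A\,V Morgan, A\,S Rapinchuk, B Sury, \emph{Bounded generation of $\SL_2$ over rings of $S$-integers with infinitely many units}, Algebra Number Theory 12 (2018) 1949--1974

\bibitem[Se]{Se} J-P Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970) 489--527

\bibitem[WZ]{WZ} D Witte, R\,J Zimmer, \emph{Actions of semisimple Lie groups on circle bundles}, Geom. Dedicata 87 (2001) 91--121

\end{thebibliography}

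\end{document}
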